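\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\dd}{\mathfrak d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\tM}{\tilde M}

\title[Uniform BV bounds for Navier--Stokes]{Uniform BV bounds and the inviscid limit for Navier--Stokes and other physical viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study one-dimensional compressible flows with initial values of small total variation, smoothed at the viscous scale. We prove that the solutions of the Navier--Stokes equations are bounded in $BV$ and stable in $L^1$, uniformly in time and in the viscosity $\nu$. They converge in $L^1$ to the small $BV$ solution of the Euler equations at the rate $\nu^{1/3}$.

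The result holds for general pressure and viscosity laws, constant viscosity included, and for the Navier--Stokes--Fourier system. It follows from an extension of the Bianchini--Bressan theorem to strictly hyperbolic conservation laws with degenerate viscosity. In this class the exponent $1/3$ is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A barotropic gas on the line, with density $\rho$ and velocity $u$, obeys
\begin{equation}\label{NS}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p)_x=\nu(\mu u_x)_x,
\end{equation}
where the pressure $p$ and the viscosity $\mu$ are functions of $\rho$. These are the Navier--Stokes equations for $\nu>0$ and the Euler equations for $\nu=0$. For a heat conducting gas, $p$, $\mu$, the internal energy $e$ and the conductivity $\mathrm k$ depend on $\rho$ and on the temperature $\theta$. The Navier--Stokes--Fourier system consists of \eqref{NS} and
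\begin{equation}\label{NSF}
\big(\rho(e+\tfrac12u^2)\big)_t+\big(\rho u(e+\tfrac12u^2)+pu\big)_x=\nu(\mu uu_x+\mathrm k\theta_x)_x.
\end{equation}
Both models have the form
\begin{equation}\label{sys}
U_t+f(U)_x=\nu(B(U)U_x)_x,\qquad U(t,x)\in\R^n.
\end{equation}
Inviscid solutions develop shocks, and the physically relevant weak solutions are expected to be the limits of \eqref{sys} as $\nu\to0$.

\vskip0.3cm
For small $BV$ data the inviscid problem is well understood. Existence goes back to Glimm \cite{Glimm}, the $L^1$ theory is presented in \cite{Bbook}, and uniqueness with no auxiliary regularity condition is proved in \cite{CKrV,BDL}. For the artificial viscosity $B=I$, Bianchini and Bressan \cite{BB} proved uniform $BV$ bounds, uniform $L^1$ stability and convergence. Bressan and Yang \cite{BY} obtained the rate $\sqrt\nu|\log\nu|$ when all fields are genuinely nonlinear. Haspot and Jana \cite{HJ} extended the $BV$ bounds to invertible viscosity matrices which commute with $Df$.

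\vskip0.3cm
A physical viscosity matrix is singular and does not commute with $Df$. The extension of \cite{BB} to semidefinite viscosities is Open Problem \#2 in Bressan's survey \cite{Bsurvey}; see also \cite[Section 2.1.3]{GQC}. For \eqref{NS}, Liu and Yu \cite{LY} proved $BV$ estimates at fixed viscosity. Chen and Perepelitsa \cite{CP} used compensated compactness to show that a subsequence converges to some finite energy solution of the Euler equations.

The closest earlier result is due to Chen, Kang and Vasseur \cite{CKV}. By the method of $a$-contraction with shifts, they proved that solutions of \eqref{NS} converge in $L^q_{\rm loc}$ to the small $BV$ solution when $p=\rho^\gamma$, $\gamma>1$, and
\begin{equation}\label{CKVhyp}
\mu(\rho)\asymp1+\rho^a,\qquad \gamma-1\le a\le\gamma,\qquad a=\gamma-1\ \text{ if }\gamma\le5/3.
\end{equation}
Meng and Vasseur \cite{MV} recently relaxed the condition at low density and treated outflow boundaries. These results exclude constant viscosity. They give no rate, and no uniform $BV$ or $L^\infty$ bound on the viscous solutions. For constant viscosity and for \eqref{NSF}, the identification of discontinuous limits has, to our knowledge, been confined to special wave patterns; see \cite{LWW,FLV} for recent examples.

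\vskip0.3cm
This paper establishes the following two facts, for both models and with no condition such as \eqref{CKVhyp}.

\vskip0.2cm
{\it Navier--Stokes solutions with smoothed small $BV$ data are bounded in $BV$ and stable in $L^1$, uniformly in time and in the viscosity.}

\vskip0.2cm
{\it They converge to the small $BV$ solution of the Euler equations, with an $L^1$ error at most of order $\nu^{1/3}t^{2/3}$.}

\section{Precise statement of the results}

Let $f$ and $B$ be smooth near a state $U_*$, and write $A=Df$. We assume:
\begin{itemize}
\item[(H1)] $A(U_*)$ has $n$ real eigenvalues $\lambda_1<\dots<\lambda_n$.
\item[(H2)] The range of $B(U)$ is a fixed subspace $\cR$. There are $c_0>0$ and a smooth symmetric positive definite matrix $A_0(U)$ such that $A_0A$ is symmetric and $A_0\xi\cdot B\xi\ge c_0|B\xi|^2$ for all $\xi$.
\item[(H3)] No eigenvector of $A(U_*)$ lies in $\ker B(U_*)$.
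\end{itemize}
Condition (H2) is Serre's dissipation condition \cite{Serre}, except that $A_0$ need not be the Hessian of an entropy. Condition (H3) is that of Shizuta and Kawashima \cite{SK}. Genuine nonlinearity is not assumed. If $B=I$, then (H1) implies the other two conditions: take $A_0=L^TL$, where the rows of $L$ are left eigenvectors of $A$.

As in \cite{CP,CKV}, the initial values of the viscous problem are regularized. For smooth $V$ set
\[
|V|_\nu=\|V-U_*\|_{L^\infty}+\sum_{k=1}^{12}\nu^{k-1}\|\partial_x^kV\|_{L^1}.
\]
Suppose that $\|U^0-U_*\|_{L^\infty}+TV(U^0)\le\eps$. If $V$ is a mollification of $U^0$ at any scale $\ell\ge\nu$, then
\begin{equation}\label{moll}
|V|_\nu\le C\eps,\qquad \|V-U^0\|_{L^1}\le C\eps\ell.
\end{equation}

\begin{theorem}\label{th1}
Assume {\rm(H1)--(H3)}. There are $\eps_0,C>0$ with the following property. If $\nu>0$ and $|U_0^\nu|_\nu\le\eps\le\eps_0$, then \eqref{sys} has a global classical solution $U^\nu$ with initial value $U^\nu_0$, and for all $t\ge0$
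\begin{equation}\label{BV}
\|U^\nu(t)-U_*\|_{L^\infty}+\|U^\nu_x(t)\|_{L^1}+\|U^\nu_t(t)\|_{L^1}\le C\eps.
\end{equation}
Two such solutions satisfy
\begin{equation}\label{stab}
\|U^\nu(t)-V^\nu(t)\|_{L^1}\le C\sum_{k=0}^3\nu^k\|\partial_x^k(U_0^\nu-V_0^\nu)\|_{L^1}.
\end{equation}
\end{theorem}

A shock $(U_-,U_+)$ of speed $\sigma$ satisfies the \emph{Liu condition} if $\sigma\le\hat\sigma$ for every shock $(U_-,\hat U)$ of speed $\hat\sigma$ with $\hat U$ between $U_-$ and $U_+$ on the same Hugoniot curve.

\begin{theorem}\label{th2}
Assume {\rm(H1)--(H3)}. There are $\eps_0,C>0$ with the following property. Let $\|U^0-U_*\|_{L^\infty}+TV(U^0)\le\eps\le\eps_0$. There is a weak solution $U$ of $U_t+f(U)_x=0$ with initial value $U^0$ such that, for all $\nu>0$, $t\ge0$ and $|U_0^\nu|_\nu\le\eps$,
\begin{equation}\label{rate}
\|U^\nu(t)-U(t)\|_{L^1}\le C\|U_0^\nu-U^0\|_{L^1}+C\eps\,\nu^{1/3}t^{2/3}.
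\end{equation}
All shocks of $U$ satisfy the Liu condition. If $U^0-U_*\in L^1$, then $U$ is the small $BV$ solution of \cite{BB}; in particular it does not depend on $B$.
\end{theorem}

\begin{corollary}\label{cor}
Theorems \ref{th1} and \ref{th2} hold for \eqref{NS} near every state where $\rho,p',\mu>0$. They hold for \eqref{NS}--\eqref{NSF}, with an equation of state satisfying the Gibbs relation, near every state where $\rho,\theta,p_\rho,e_\theta,\mu,\mathrm k>0$.
\end{corollary}

\begin{theorem}\label{th3}
There is a strictly hyperbolic $4\times4$ system with $B=I$ and the following property. For each small $\eps$ there is $c>0$ such that, for each small $\nu$, some initial value $U^0=U_0^\nu$ with $|U^0|_\nu\le\eps$ gives $\|U^\nu(1)-U(1)\|_{L^1}\ge c\nu^{1/3}$.
\end{theorem}

Corollary \ref{cor} applies in particular to the mollified data constructed in \cite[Lemma 2.1]{CKV}. For such data it removes the $\gamma$-law and \eqref{CKVhyp} from the main theorem of \cite{CKV}, and adds \eqref{BV}--\eqref{rate}. However, \cite{CKV} also allows viscous data which are close to $U^0$ only in $L^1$ and in energy, and deduces a weak/$BV$ stability theorem. We do not recover that part. We do not treat discontinuous viscous data or nonconservative systems. Nor do we claim that $1/3$ is optimal for gas dynamics, where \cite{BY} suggests a better rate.

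\section{The Bianchini--Bressan theory for artificial viscosity}

A viscous shock is stationary in its own frame. Any error term which does not vanish on it therefore has an infinite integral in time. For this reason Bianchini and Bressan \cite{BB} decompose $U_x$ into gradients of travelling waves, which they select on a center manifold. They bound the resulting errors by energy estimates and three functionals. A transversal potential measures the crossing of different families. A length functional and an area functional measure the variation of the speed within one family.

We follow this strategy, and Lemmas \ref{length}, \ref{trans} and \ref{area} are counterparts of their length, transversal and area estimates. Their functionals, however, rely on scalar second order equations for the wave strengths. A physical viscosity couples the families already at the linear level, and produces dispersive terms of all orders. We therefore need a different decomposition and different proofs of the three estimates.

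\section{Main idea of the proof}

Take $\nu=1$ and $U_*=0$. The linearization of \eqref{sys} at a solution $U$ is
\[
\cL Z=Z_t+(\Sigma Z)_x,\qquad \Sigma Z=\hat AZ-B(U)Z_x,\qquad \hat AZ=A(U)Z-(DB(U)Z)U_x.
\]
We have $\cL U_x=\cL U_t=0$ and $\Sigma U_x=-U_t$.

\subsection{The speed as an operator}
The gradient of a travelling wave of speed $\zeta$ is an eigenfunction of $\Sigma$ with eigenvalue $\zeta$. If it is written as $w\,r$ with $w$ scalar, then $w_t+\zeta w_x=0$ and $w_x=\kappa w$ for some function $\kappa$. We construct approximate profiles $r,\kappa$ which are holomorphic in $\zeta$ near $\lambda_i$. Instead of selecting a speed at each point, we replace $\zeta$ by the operator $\Lambda=\lambda_i+\delta S$, where $S$ is the shift on $\ell^2$. The wave strength becomes a function $M$ with values in $\ell^2$, which approximately solves the \emph{linear} equations
\[
M_t+\Lambda M_x=0,\qquad M_x=\kappa(t,x,\Lambda)M.
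\]
One may view $M$ as the sequence of moments of a distribution of speeds. Because $\kappa$ decreases in $\zeta$, these two equations make $\int|M|\,dx$ decrease. The same computation applies to tensor products $M(x)\otimes\tM(y)$, and this yields the interaction estimates. The remaining part of the solution is exponentially damped by (H3).

\subsection{The uniform estimates}
The main technical result is the following. In the three statements below, $\eps$ is small.

\begin{theorem}\label{main}
Let $\nu=1$, $U_0\in C_c^\infty$ and $|U_0|_1\le\eps$. The solution is global, and $\|U_x(t)\|_{W^{10,1}}\le C\eps$ for all $t$. If $\cL Z=0$ and $Z(0)\in C_c^\infty$, then $\|Z(t)\|_{L^1}\le C\|Z(0)\|_{W^{3,1}}$.
\end{theorem}

The rate comes from a bound on the derivative with respect to $\nu$.

\begin{proposition}\label{dnu}
In the setting of Theorem \ref{main}, if $\cL Z=(BU_x)_x$ and $Z(0)=0$, then $\|Z(t)\|_{L^1}\le C\eps(1+t)^{2/3}$.
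\end{proposition}

\begin{proposition}\label{liu}
Let $U$ be an $L^1_{\rm loc}$ limit, as $\nu\to0$, of solutions with $U_0^\nu\in C_c^\infty$ and $|U_0^\nu|_\nu\le\eps$. Then every approximate jump of $U$ satisfies the Liu condition.
\end{proposition}

Section \ref{s:proof} deduces Theorems \ref{th1} and \ref{th2} from these statements. Sections \ref{s:energy}--\ref{s:inter} contain the energy estimates, the profiles and the interaction estimates. Theorem \ref{main} and the two propositions are proved in Sections \ref{s:main}--\ref{s:liu}, and Theorem \ref{th3} in the appendix.

\section{Proof of the main Theorems}\label{s:proof}

We use the standard local theory of smooth solutions \cite{Kaw,Serre2}: existence, uniqueness, differentiable dependence on parameters, and continuation while $U$ is small in $W^{2,\infty}$. It rests only on the energy estimate in Step 1 of Lemma \ref{energy}, which on bounded time intervals needs no hypothesis beyond (H2). That estimate also gives the solvability and smoothness of the linear problems below.

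\subsection{Proof of Theorem \ref{th1}}
By scaling, assume $\nu=1$. For data in $C_c^\infty$, \eqref{BV} follows from Theorem \ref{main}. Join two such data by a segment. The derivative of the solution along the segment solves $\cL Z=0$, which gives \eqref{stab}.

A general datum is the limit of $\vartheta(x/R)U_0$ as $R\to\infty$, where $\vartheta$ is a cutoff. These data have norm at most $C\eps$. A subsequence of the solutions converges in $C^2_{\rm loc}$ by Theorem \ref{main}, and the estimates pass to the limit. \qed

\subsection{Proof of Theorem \ref{th2}}
Write $U^\nu[V]$ for the solution with initial value $V$. Let $V\in C_c^\infty$ and $|V|_\nu\le\eps$. Then $|V|_s\le\eps$ for $s\le\nu$. Moreover $\partial_sU^s[V](t,x)=s^{-1}Z(t/s,x/s)$, with $Z$ as in Proposition \ref{dnu} for the rescaled solution. Hence, for $\nu'\le\nu$,
\[
\|U^\nu[V](t)-U^{\nu'}[V](t)\|_{L^1}\le C\eps\int_0^\nu(1+t/s)^{2/3}ds\le C\eps(\nu+\nu^{1/3}t^{2/3}).
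\]
This extends to general $V$ by cutoff. If also $|V'|_{\nu'}\le\eps$, then \eqref{stab} gives
\begin{equation}\label{cauchy}
\|U^\nu[V](t)-U^{\nu'}[V'](t)\|_{L^1}\le C\|V-V'\|_{L^1}+C\eps(\nu+\nu^{1/3}t^{2/3}).
\end{equation}
Let $V'$ be the mollification of $U^0$ at scale $\nu'$. By \eqref{moll} and \eqref{cauchy}, $U^{\nu'}[V']$ has a limit $U$ as $\nu'\to0$. By \eqref{BV}, $U$ is a weak solution, Lipschitz in time for the $L^1$ distance, with total variation at most $C\eps$. Letting $\nu'\to0$ in \eqref{cauchy} proves \eqref{rate} for $t\ge\nu$. For $t\le\nu$ it follows from the Lipschitz bounds in time.

Proposition \ref{liu} applies to $U$ by a diagonal argument. Bressan and De Lellis \cite[Theorem 1.1]{BDL} proved that a weak solution which is $L^1$-continuous in time, takes values in the domain of the semigroup of \cite{BB}, and satisfies the Liu condition at its approximate jumps, is a trajectory of that semigroup. The domain contains all integrable functions of sufficiently small total variation, so the last assertion follows. \qed

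\subsection{Proof of Corollary \ref{cor}}
Both Euler systems are strictly hyperbolic under the stated conditions. Write $du=du(\xi)$ and $d\theta=d\theta(\xi)$.

For \eqref{NS}, $B\xi=(0,\mu\,du)$. The Hessian $A_0$ of the energy gives $A_0\xi\cdot B\xi=\mu\,du^2$. Both eigenvectors have $du\ne0$.

For \eqref{NS}--\eqref{NSF}, $B\xi=(0,\mu\,du,\mu u\,du+\mathrm k\,d\theta)$. Let $s$ be the specific entropy. The function $-\rho s$ has a positive definite Hessian $A_0$, and the last two components of its gradient are $u/\theta$ and $-1/\theta$. Thus $A_0\xi\cdot B\xi=\mu\,du^2/\theta+\mathrm k\,d\theta^2/\theta^2$. The acoustic eigenvectors have $du\ne0$. The contact eigenvector has $du=dp=0$, hence $d\theta\ne0$ because $p_\rho>0$. \qed

\section{Weighted energy estimates}\label{s:energy}

From now on $\nu=1$. After a linear change of variables, $A_0(0)=I$ and $A_*:=A(0)={\rm diag}(\lambda_i)$. Put $B_*=B(0)$ and $d_i=B_*e_i\cdot e_i$. By (H2) and (H3), $d_i>0$.

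We use small parameters $\beta,\alpha,\delta,\varrho,\eps$, chosen in this order. Throughout, $U$ is a solution on $[0,T]$ with $U_0\in C_c^\infty$, $|U_0|_1\le\eps$, and
\begin{equation}\label{boot}
\sup_{t\le T}\|U(t)\|_{W^{10,\infty}}\le\varrho.
\end{equation}
No constant depends on $T$, $\varrho$ or $\eps$. Constants denoted by $C_*$ or $O(\cdot)$ do not depend on $\delta$ either.

For $x\in\R$, let $\omega(y)=e^{-2\alpha|x-y|}$ and
\[
\|Z\|_{m,x}^2=\sum_{j\le m}\int\omega|\partial_y^jZ|^2dy,\qquad \|Z\|_{X^m}=\int\|Z\|_{m,x}\,dx.
\]
Then $W^{m+1,1}\subset X^m\subset W^{m,1}$, and $|\partial^jZ(x)|\le C\|Z\|_{m,x}$ for $j<m$. In this section $Z$ may take values in $\R^n\otimes\mathcal H$, for any real Hilbert space $\mathcal H$. We write $G\in\cR$ if $G$ takes values in $\cR\otimes\mathcal H$.

For each $i$, let $\Gamma=\beta\,{\rm diag}(-1,\dots,-1,1,\dots,1)$, with $i$ minus signs, and define
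\begin{align*}
A^iZ&=(A_*-\lambda_i)Z-\beta Z_iB_*e_i,\\
\cL^iZ&=\cL Z-\beta(Z_i)_yB_*e_i+\Gamma(A^iZ-BZ_y).
\end{align*}
Here $Z_i$ is the $i$-th component of $Z$. Part (a) below is a localized form of the damping estimates in \cite{Kaw,MZ}.

\begin{lemma}\label{energy}
Let $1\le m\le9$. For each $x$ there is a quantity $\cE(t)$, uniformly equivalent to $\|Z(t)\|_{m,x}$, with the following properties.

{\rm(a)} If $\cL Z=F$, then
\[
\cE'+c\cE\le C\|F\|_{m,x}+C\int e^{-\alpha|x-y|}|Z|\,dy.
\]
This also holds for $m=10$ when $Z=U_y$.

{\rm(b)} If $\cL^iZ=F+G_y$ with $G\in\cR$, then
\[
(\cE^2)'+c\cE^2\le C\cE\|F\|_{m,x}+C\|G\|_{m,x}^2.
\]
\end{lemma}

\begin{proof}
We drop the index $x$ and write $Z^j=\partial_y^jZ$. In Steps 1 and 2 we assume $\cL Z=F+G_y$ with $G\in\cR$, and the constants do not depend on $\alpha,\beta$.

\emph{Step 1.} If $\xi\in\ker B$, then (H2) applied to $\xi+s\xi'$, $s\in\R$, gives $A_0\xi\perp\cR$. Since $B$ has constant rank,
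\begin{equation}\label{perp}
|A_0\xi\cdot w|\le C|B\xi||w|\qquad(\xi\in\R^n,\ w\in\cR).
\end{equation}
Differentiating the equation,
\[
Z^j_t+AZ^j_y-(BZ^j_y)_y=\partial_y^j(F+G_y)+F_j+\partial_yG_j,
\]
where $F_j=-[\partial_y^{j+1},A]Z$ and $G_j=[\partial_y^j,B]Z_y+\partial_y^j((DB\,Z)U_y)\in\cR$. By \eqref{boot}, $|F_j|+|G_j|\le C\varrho\sum_{l\le j}|Z^l|$. If $j=10$ and $Z=U_y$, the only derivative not covered by \eqref{boot} is $\partial_y^{11}U=Z^{10}$. It is multiplied by $U_y$, so the bound persists.

Multiply by $2\omega A_0Z^j$, integrate by parts, and use (H2) and \eqref{perp}. With $\cD_1^2=\sum_{j\le m}\|BZ^{j+1}\|_0^2$ and $\cD_2=\|Z_y\|_{m-1}$, we get
\begin{multline*}
\frac d{dt}\sum_{j\le m}\int\omega A_0Z^j\cdot Z^j+c_0\cD_1^2\le2\int\omega A_0Z\cdot(F+G_y)\\
+C\cD_2\|F\|_m+C\|G_y\|_{m-1}^2+C(\alpha+\varrho)\|Z\|_m^2.
\end{multline*}

\emph{Step 2.} Define a skew matrix by $K_{kl}=B_*e_k\cdot B_*e_l/(\lambda_k-\lambda_l)$ for $k\ne l$. Then
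\[
2KA_*\xi\cdot\xi+|B_*\xi|^2=\sum_l|B_*e_l|^2|\xi_l|^2\ge c|\xi|^2.
\]
For $j<m$,
\[
\frac d{dt}\int\omega KZ^j\cdot Z^{j+1}=2\int\omega KZ^j_t\cdot Z^{j+1}-\int\omega'KZ^j\cdot Z^j_t,
\]
while $\|Z_t+A_*Z_y\|_{m-1}\le C(\cD_1+\varrho\|Z\|_m+\|F\|_m+\|G_y\|_{m-1})$. For a small fixed $\theta$, put
\[
\cE^2=\sum_{j\le m}\int\omega A_0Z^j\cdot Z^j+\theta\sum_{j<m}\int\omega KZ^j\cdot Z^{j+1},\qquad\cD=\cD_1+\cD_2.
\]
Young's inequality gives
\begin{multline}\label{basic}
(\cE^2)'+c\cD^2\le2\int\omega A_0Z\cdot(F+G_y)\\
+C(\cD_2+\alpha\cE)\|F\|_m+C\|G_y\|_{m-1}^2+C(\alpha+\varrho)\cE^2.
\end{multline}
We have $\cE^2\le C(\cD^2+\|Z\|_0^2)$, and $\|Z\|_0^2\le C\cE\int e^{-\alpha|x-y|}|Z|$ by the Sobolev inequality. This proves (a).

\emph{Step 3.} For (b), apply \eqref{basic} with $F+F^\flat$ and $G+G^\flat$, where $F^\flat=-\Gamma(A^iZ-BZ_y)$ and $G^\flat=\beta Z_iB_*e_i$. With $Z'=Z-Z_ie_i$,
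\[
\|F^\flat\|_m\le C\beta(\cD+\|Z'\|_0+\beta\|Z\|_0),\qquad\|G^\flat_y\|_{m-1}\le C\beta\cD.
\]
By the choice of signs in $\Gamma$,
\begin{align*}
Z\cdot\Gamma A^iZ&\ge\beta\sum_{l\ne i}|\lambda_l-\lambda_i||Z_l|^2+\beta^2d_i|Z_i|^2-C\beta^2|Z_i||Z'|\\
&\ge c\beta|Z'|^2+c\beta^2|Z|^2.
\end{align*}
Up to $O(\varrho)(|Z|^2+|Z_y|^2)$, the rest of $A_0Z\cdot(F^\flat+G^\flat_y)$ is $\beta Z\cdot C_1Z_y$ for a constant matrix $C_1$. Its $(i,i)$ term is an exact derivative. In the other terms we integrate by parts so that a component of $Z'$ is undifferentiated. The contribution is at most $C\beta\cD\|Z'\|_0+C\alpha\cE^2$.

Altogether, $F^\flat$ and $G^\flat$ add to the right side of \eqref{basic} at most
\[
-c\beta\|Z'\|_0^2-c\beta^2\|Z\|_0^2+C\beta\cD(\cD+\|Z'\|_0+\beta\|Z\|_0)+C(\alpha+\varrho)\cE^2.
\]
Fix $\beta$ small, then take $\alpha,\varrho\ll\beta^2$. Young's inequality gives (b).
\end{proof}

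\begin{lemma}\label{damped}
Let $\Pi$ be a Fourier multiplier with an even symbol $0\le\chi\in C_c^\infty$, $\chi(0)=1$. Let $m\in\{1,2\}$, and let $\varrho$ be small depending on $\chi$. If $\cL Y+\Pi Y=F$, then
\[
\sup_t\|Y\|_{X^m}+\int_0^T\|Y\|_{X^m}dt\le C\|Y(0)\|_{X^m}+C\int_0^T\|F\|_{X^m}dt.
\]
\end{lemma}

\begin{proof}
Integrating Lemma \ref{energy}(a) in $x$ and $t$ gives the inequality with an extra term $C\int_0^T\|Y\|_{L^1}dt$. Let $\Pi_R$ have symbol $\chi(k/R)$. Since $\|Y-\Pi_RY\|_{L^1}\le CR^{-1}\|Y\|_{X^1}$, this part of $Y$ is absorbed for a large fixed $R$.

The function $\Pi_RY$ solves the constant coefficient equation with symbol $\mathrm ikA_*+k^2B_*+\chi(k)$. Its source has $L^1$ norm at most $C(\|F\|_{L^1}+\varrho\|Y\|_{X^1})$. An eigenvalue of the symbol, with unit eigenvector $\xi$, has real part at least $c_0k^2|B_*\xi|^2+\chi(k)$. This is positive by (H3). Hence, on the support of $\chi(\cdot/R)$, the symbol of the semigroup and its $k$-derivatives decay exponentially in time. So does the $L^1$ norm of the truncated kernel. Duhamel's formula completes the proof.
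\end{proof}

\section{Construction of the wave profiles}\label{s:prof}

Fix a family $i$. Objects attached to it will later carry a superscript $i$.

\subsection{Profiles with a complex speed}
Consider the equations
\[
(A_*-\zeta)r_*=\kappa_*B_*r_*,\qquad \kappa_*=\beta((r_*)_i-1).
\]
At the solution $(r_*,\zeta)=(e_i,\lambda_i)$, the Jacobian in $r_*$ is $A^i$. Its determinant is $-\beta d_i\prod_{l\ne i}(\lambda_l-\lambda_i)\ne0$. So there is a holomorphic solution $r_*(\zeta)$ near $\lambda_i$. The $i$-th equation gives $\kappa_*'(\lambda_i)=-1/d_i$.

\begin{lemma}\label{prof}
There are $\delta_0>0$, depending on $\alpha,\beta$, and a smooth function $r(t,x,\zeta)$, holomorphic in $|\zeta-\lambda_i|<\delta_0$ and real for real $\zeta$, with the following properties. Put
\[
\kappa=\beta(r_i-1),\qquad g=(\Sigma-\zeta)r-\kappa Br,\qquad\dot r=r_t+\zeta r_x.
\]
Then, uniformly in $t$ and $\zeta$,
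\begin{gather}
\dot r+g_x+\Gamma g=0,\label{req}\\
\|r-r_*\|_{W^{7,\infty}}+\|g\|_{W^{6,\infty}}+\|\dot r\|_{W^{5,\infty}}=O(\varrho),\label{rb}\\
\cL^i\dot r=a_1\dot r+(a_2\dot r)_x+\sum_{l=0}^2b_l\,\partial_x^l(U_t+\zeta U_x).\label{rdot}
\end{gather}
The matrices $a_l,b_l$ are holomorphic in $\zeta$, and $a_2$ has range in $\cR$. In $W^{5,\infty}$ we have $a_l=O(\varrho+|\zeta-\lambda_i|)$ and $b_l=O(1)$.
\end{lemma}

\begin{proof}
We solve \eqref{req} with $r(0)=r_*$. For $q=r-r_*$ it reads $\cL^iq=F+G_x$, where
\begin{align*}
G&=\kappa_*(B-B_*)r_*+\beta q_i(Br_*-B_*e_i)+(\kappa_*+\beta q_i)Bq\in\cR,\\
F&=-\hat A_xr_*-\Gamma\big((\lambda_i-\zeta)q+(\hat A-A_*)(r_*+q)-G\big).
\end{align*}
These are polynomials of degree two in $q$. In $W^{8,\infty}$, their constant terms are $O(\varrho)$ and their linear coefficients are $O(\varrho+|\zeta-\lambda_i|)$.

The norm $\sup_{t,x}\|\cdot\|_{8,x}$ is an algebra norm, up to a constant. By Lemma \ref{energy}(b), the solution map $(F,G)\mapsto q$ is bounded for this norm. For small $\delta_0$ and $\varrho$, Picard iteration therefore converges in a ball of radius $O(\varrho)$, uniformly in $\zeta$. This gives holomorphy and \eqref{rb}. Smoothness follows from the higher order energy estimates.

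The coefficients of the equation depend on $(t,x)$ only through $U,U_x,U_{xx}$. Applying $\partial_t+\zeta\partial_x$ gives \eqref{rdot}, with $a_1=D_qF$ and $a_2=D_qG$.
\end{proof}

\subsection{Substitution of the shift}
Let $H$ be the real space $\ell^2(\{0,1,\dots\})$. Put $(SM)_k=M_{k+1}$ and $\pi M=M_0$. Note that $SS^*=I$. Assume $\delta\ll\delta_0$ and $\varrho\le\delta^2$, and put $\Lambda=\lambda_i+\delta S$.

If $a$ is holomorphic near the disc $|\zeta-\lambda_i|\le2\delta$, its Taylor series defines $a(\Lambda)$, and $\|a(\Lambda)\|\le2\sup|a|$ on that disc. Scalar functions of $\Lambda$ commute. Unless an argument is shown, $r,\kappa,g,\dot r,r_*,\kappa_*$ are from now on evaluated at $\Lambda$. We have
\begin{equation}\label{kflat}
\kappa=-\frac\delta{d_i}S+\kappa^\flat,\qquad\|\kappa^\flat\|_{W^{7,\infty}}=O(\delta^2).
\end{equation}
Estimating a difference quotient on the circle $|\zeta-\lambda_i|=2\delta$, we also get, for $s\in[-1,1]$,
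\begin{equation}\label{mono}
\kappa=\kappa(t,x,\lambda_i+\delta s)+\Big(-\frac\delta{d_i}+O(\delta^2)\Big)(S-s).
\end{equation}

For $M(t,x)\in H$, define
\[
\cT M=M_t+\Lambda M_x,\qquad DM=M_x-\kappa M.
\]
The definition of $g$ gives two identities in $\R^n\otimes H$:
\begin{align}
\Sigma(rM)&=r\Lambda M+gM-Br\,DM,\label{id1}\\
\cL(rM)&=\dot rM+r\,\cT M+(gM-Br\,DM)_x.\label{id2}
\end{align}

\subsection{Estimate of the profile errors}
We bound $\dot rM$ and $gM$ by a quantity which vanishes when $U$ and $M$ travel at the same speed. For fixed $x$, consider the functions of $(t,y)$
\[
W_M=U_t(t,y)\otimes M(t,x)+U_y(t,y)\otimes\Lambda M(t,x),\qquad P_M=\dot r(t,y)M(t,x).
\]
Set
\begin{align*}
\cI(M)&=\int_0^T\!\!\iint e^{-\alpha|x-y|}|W_M|\,dy\,dx\,dt,\\
\cK(M)&=\int_0^T\!\!\int\big(\|W_M\|_{7,x}+\|P_M\|_{5,x}\big)dx\,dt.
\end{align*}
We write $\|\cdot\|_1$ for the $L^1$ norm in all variables, time included. By \eqref{boot} and \eqref{rb},
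\begin{equation}\label{Ktriv}
\cK(M)\le C\varrho\|M\|_1,\qquad\cK(\Lambda M)\le C\cK(M).
\end{equation}

\begin{lemma}\label{errors}
Let $M(0)=0$ and $R=\cT M-\Lambda DM$. Then
\begin{gather*}
\cK(M)\le C\cI(M)+C\cK(R),\\
\sum_{l\le4}\big(\|(\partial_x^l\dot r)M\|_1+\|(\partial_x^lg)M\|_1\big)\le C\cK(M).
\end{gather*}
\end{lemma}

\begin{proof}
We have $M_t=-\Lambda\kappa M+R$. Fix $x$ and let the operators act in $(t,y)$. Since $\cL U_t=\cL U_y=0$, and by \eqref{rdot},
\begin{align*}
\cL W_M&=-\Lambda\kappa(t,x)W_M+W_R,\\
\cL^iP_M&=(a_1-\Lambda\kappa(t,x))P_M+(a_2P_M)_y+\sum_{l\le2}b_l\partial_y^lW_M+P_R.
\end{align*}
The operators $\Lambda\kappa$, $a_1(\Lambda)$ and $a_2(\Lambda)$ are $O(\delta)$, so the damping in Lemma \ref{energy} absorbs them. Apply part (a) with $m=7$ to $W_M$, and part (b) with $m=5$ to $P_M$. Integration in $t$ and $x$ gives the first bound.

By \eqref{req}, $g(t,y)M(t,x)$ is the bounded solution $w$ of $w_y+\Gamma w=-P_M$. The kernel of $(\partial_y+\Gamma)^{-1}$ is bounded by $e^{-\beta|y|}$, and $\alpha\le\beta/2$. Hence $\|w\|_{5,x}\le C\|P_M\|_{5,x}$. Evaluating the derivatives of $w$ and $P_M$ at $y=x$ gives the second bound.
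\end{proof}

\section{Interaction estimates}\label{s:inter}

We treat functions of one and of two space variables together. Let $k\in\{1,2\}$, and attach a family $i_a$ to each variable $x_a$, $a\le k$. We also write $(x_1,x_2)=(x,y)$. Let $N$ take values in a finite direct sum of copies of the Hilbert space $H^{\otimes k}$. We assume that $N$ is Lipschitz, that $N$ and its first derivatives are integrable, and that $N(0)=0$.

Let $S_a$ be the shift in the $a$-th factor, and put
\[
\Lambda_a=\lambda_{i_a}+\delta S_a,\qquad\cT=\partial_t+\sum_a\Lambda_a\partial_a,\qquad D_a=\partial_a-\kappa^{i_a}(t,x_a,\Lambda_a).
\]
Define the seminorm $\br N=\|\cT N\|_1+\sum_a\|D_aN\|_1$. Since $S_a$ commutes with these operators, $\br{S_aN}\le\br N$.

For Proposition \ref{dnu} we need a smaller quantity. Let $\dd(N)$ be the infimum of $\|\mm\|_1$ over the functions $\mm\ge0$ such that
\begin{equation}\label{defect}
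|\cT N|\le\mm,\qquad|D_aN|\le\mm+\sqrt{\mm|N|}.
\end{equation}
Clearly $\dd(N)\le\br N$.

\subsection{An approximate conservation law}
Where $N\ne0$, put
\[
s_a=\langle N,S_aN\rangle/|N|^2\in[-1,1],\qquad V_a=(S_a-s_a)N.
\]
Thus $V_a\perp N$ and $|V_a|\le|N|$. Where $N=0$, all such quotients are taken to be zero.

\begin{lemma}\label{length}
We have
\begin{equation}\label{cons}
|N|_t+\sum_a\partial_a\big((\lambda_{i_a}+\delta s_a)|N|\big)=\mathfrak f,
\end{equation}
where
\[
\sup_t\|N(t)\|_{L^1}+\|\mathfrak f\|_1+\sum_a\big\||V_a|^2/|N|\big\|_1\le C\dd(N).
\]
\end{lemma}

\begin{proof}
The functions $|N|$ and $s_a|N|$ are Lipschitz, and their derivatives vanish a.e.\ on $\{N=0\}$. Elsewhere, differentiation gives
\[
|N|\,\mathfrak f=\langle N,\cT N\rangle+\delta\sum_a\langle\partial_aN,V_a\rangle.
\]
By \eqref{mono} with $s=s_a$,
\begin{equation}\label{ode}
\partial_aN=\bar\kappa_aN+\Big(-\frac\delta{d_{i_a}}+O(\delta^2)\Big)V_a+D_aN,
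\end{equation}
where $\bar\kappa_a=O(\delta)$ is a scalar. Since $V_a\perp N$, \eqref{defect} and Young's inequality give
\[
\mathfrak f\le C\mm-c\sum_a|V_a|^2/|N|.
\]
All three bounds follow, because $\int_0^t\!\int\mathfrak f=\|N(t)\|_{L^1}\ge0$.
\end{proof}

Write $M\otimes\tM$ for $M(t,x)\otimes\tM(t,y)$. The product rule and Lemma \ref{length} give
\begin{equation}\label{prod}
\br{M\otimes\tM}\le C\br M\br\tM,\qquad\dd(M\otimes\tM)\le C\dd(M)\dd(\tM).
\end{equation}
For the second bound, use $\mm(x)|\tM(y)|+|M(x)|\tilde\mm(y)$ in \eqref{defect}. In the rest of this section $k=2$, and integrals are over $(t,x,y)$.

\subsection{Waves of different families}

\begin{lemma}\label{trans}
If $i_1\ne i_2$ and $0\le\varphi\in L^1(\R)$, then $\int\varphi(x-y)|N|\le C\|\varphi\|_{L^1}\dd(N)$.
\end{lemma}

\begin{proof}
Test \eqref{cons} with $\int_{-\infty}^{x-y}\varphi$. The relative speed $\lambda_{i_1}-\lambda_{i_2}+\delta(s_1-s_2)$ has a fixed sign and stays away from zero.
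\end{proof}

\subsection{Waves of the same family}
The next lemma is the central estimate. Let $N_{00}$ denote the $(0,0)$ coordinates of $N$.

\begin{lemma}\label{area}
If $i_1=i_2$ and $N_{00}(t,x,x)=0$ for all $t,x$, then $\int e^{-\alpha|x-y|}|N|\le C\dd(N)$.
\end{lemma}

\begin{proof}
Let $\mm$ satisfy \eqref{defect} and put $d=d_{i_1}$. Passing to a moving frame, we may assume $\lambda_{i_1}=0$. Set
\[
L=\delta^{-3/2}\ge1/\alpha,\qquad\varphi={\rm sech}\frac{x-y}L,\qquad\|N\|_\varphi=\int\varphi|N|.
\]
It suffices to bound $\|N\|_\varphi$. We have $|D_aN|\le\delta^2|N|+C\mm$. So \eqref{kflat} gives
\begin{equation}\label{fick}
\delta S_aN=-d\,\partial_aN+b_a,\qquad|b|\le C_*\delta^2|N|+C\mm.
\end{equation}
With $b_a'=\langle N,b_a\rangle/|N|$, it follows that
\begin{equation}\label{heat}
N_t-d\Delta N=\cT N-{\rm div}\,b,\qquad|N|_t-d\Delta|N|=\mathfrak f-{\rm div}\,b'.
\end{equation}

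\emph{Step 1: $N_{00}$ carries most of the norm.} Let $G_s$ be the kernel of $e^{sd\Delta}$, and extend $N$ by zero for $t<0$. By \eqref{heat},
\[
\nabla G_1*N(t)=\nabla G_{1+L^2}*N(t-L^2)+\int_0^{L^2}\nabla G_{1+s}*(\cT N-{\rm div}\,b)(t-s)\,ds.
\]
Since $|\nabla\varphi|\le2\varphi/L$, convolution with $\nabla^jG_{1+s}$ has norm $O((1+s)^{-j/2})$ on $L^1(\varphi)$, for $s\le L^2$ and $j\le2$. Hence
\[
\|\nabla G_1*N\|_\varphi\le C_*(L^{-1}+\delta^2\log L)\|N\|_\varphi+C\|\mm\|_1.
\]
By \eqref{fick}, we also have
\[
\|N-G_1*N\|_\varphi\le C_*\|\nabla N\|_\varphi\le C_*\delta\|N\|_\varphi+C\|\mm\|_1.
\]
Convolving \eqref{fick} with $G_1$ and using these two bounds, we obtain
\begin{equation}\label{st1}
\|S_1N\|_\varphi+\|S_2N\|_\varphi\le C_*\delta^{1/2}\|N\|_\varphi+C\|\mm\|_1.
\end{equation}

\emph{Step 2: reduction to a strip.} Test the second equation in \eqref{heat} with $\varphi$. Since $\Delta\varphi=2L^{-2}(\varphi-2\varphi^3)$ and $\delta^2L=\delta^{1/2}$, Lemma \ref{length} gives
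\[
\int(\varphi-2\varphi^3)|N|\le C_*\delta^{1/2}\|N\|_\varphi+C\|\mm\|_1.
\]
Outside $\Omega=\{|x-y|\le2L\}$ we have $2\varphi^2\le1/4$. Thus, for small $\delta$,
\begin{equation}\label{st2}
\|N\|_\varphi\le4\int_\Omega\varphi|N|+C\|\mm\|_1.
\end{equation}

\emph{Step 3: a Poincar\'e inequality.} By \eqref{ode},
\[
|\partial_yN_{00}|\le C(|N_{00}|+|V_2|+|D_2N|).
\]
As $N_{00}$ vanishes at $y=x$, Gronwall's lemma applies in $y$. Together with the Cauchy--Schwarz inequality and Lemma \ref{length}, it gives
\begin{equation}\label{st3}
\int_\Omega|N_{00}|\le C\int_\Omega(|V_2|+|D_2N|)\le C\big(\|\mm\|_1\|N\|_\varphi\big)^{1/2}+C\|\mm\|_1.
\end{equation}
Finally, $|N|\le|N_{00}|+|S_1N|+|S_2N|$. Insert \eqref{st1} and \eqref{st3} in \eqref{st2}. For small $\delta$ we get $\|N\|_\varphi\le C\|\mm\|_1$.
\end{proof}

\begin{proposition}\label{inter}
For $M$ and $\tM$ of any two families, equal or not,
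\[
\int e^{-\alpha|x-y|}|(\Lambda_1-\Lambda_2)(M\otimes\tM)|\le C\br M\br\tM.
\]
\end{proposition}

\begin{proof}
For different families, use Lemma \ref{trans} and \eqref{prod}. For equal families, put $M\wedge\tM=M\otimes\tM-\tM\otimes M$. Its $(0,0)$ coordinate vanishes on the diagonal, and
\begin{equation}\label{wedge}
(S_1-S_2)(M\otimes\tM)=S_1(M\wedge\tM)+(S\tM)\wedge M.
\end{equation}
Apply Lemma \ref{area} and \eqref{prod} to the two wedge products.
\end{proof}

\subsection{A long range estimate}
The last estimate is needed only for the rate and for the Liu condition. It uses a virial argument in the spirit of Bony's functional \cite{Bony}. Put
\[
Q=S_1-S_2,\qquad\psi(z)=\max(-h,\min(z,h)).
\]

\begin{lemma}\label{long}
Let $i_1=i_2$, $h>0$ and $0<\theta\le1$. For every time interval $I$,
\[
\int_I\iint_{|x-y|<h}|QN|\le C\br N\Big(\frac h\theta+\theta|I|+\frac1{\theta^2}\Big).
\]
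\end{lemma}

\begin{proof}
Assume $\br N\le1$. Let $X$ be the integral and $\Omega$ its domain. Let $s_a,V_a$ be associated with the pair $(\theta N,QN)$, and put $s=s_1-s_2$, $V=V_1-V_2$. By Lemma \ref{length},
\[
\int_\Omega|V|\le C(X+\theta|I|)^{1/2}.
\]
Let $N^\pm=(Q\pm\theta)N$. Since $V=(Q-s)(\theta N,QN)$,
\[
|QN-sN|\le|V|/\theta,\qquad|QN^\pm-sN^\pm|\le2|V|.
\]
Test \eqref{cons} for $N^+$ and for $N^-$ with $\psi(x-y)$ over $I$, and subtract. This gives
\[
\int_\Omega s\Phi\le Ch+4\int_\Omega|V|,\qquad\Phi:=|N^+|-|N^-|=\frac{4\theta\langle QN,N\rangle}{|N^+|+|N^-|}.
\]
If $|s|\ge\theta$ and $\theta|s||N|>2|V|$, then $|QN-sN|\le|s||N|/2$, and so $s\Phi\ge\frac25\theta|s||N|$. Otherwise $\theta|s||N|\le\theta^2|N|+2|V|$, while $|s\Phi|\le2\theta|s||N|$. In both cases
\[
\theta|QN|\le\tfrac52s\Phi+C(\theta^2|N|+|V|).
\]
Thus $\theta X\le Ch+C\theta^2|I|+C(X+\theta|I|)^{1/2}$, which implies the claim.
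\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:main}

\subsection{Decomposition into waves}
For small real $k$, define $z_i(k)$ near $0$ by $\kappa_*^i(\lambda_i+\delta z_i(k))=\mathrm ik$. Let $l_i(k)$ be the basis dual to the vectors $r_*^i(\lambda_i+\delta z_i(k))$. Choose $\chi$ as in Lemma \ref{damped}, supported where these are defined and $|z_i|\le1/2$. Define the Fourier multipliers
\[
\widehat{J^iY}(k)=\chi(k)\,\big(l_i(k)\hat Y(k)\big)\,\big(1,z_i(k),z_i(k)^2,\dots\big).
\]
Their kernels are real Schwartz functions with values in $H$. The sequence above is an eigenvector of $S$ with eigenvalue $z_i(k)$. Therefore
\begin{equation}\label{J}
(\partial_x-\kappa_*^i)J^i=0,\qquad\sum_i\pi r_*^iJ^i=\Pi.
\end{equation}

We treat together the equations $\cL Z=\tau(BU_x)_x$, $\tau\in\{0,1\}$, with $Z(0)\in C_c^\infty$. Define $M^i$, $E^i$ and $Y$ by
\begin{equation}\label{dec}
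\begin{gathered}
Z=Y+\sum_i\pi r^iM^i,\qquad E^i=DM^i+\tau\tM^i,\\
\cT M^i=\Theta^iE^i+J^iY,\qquad M^i(0)=0,\qquad\Theta^i=d_i\partial_x-\frac\delta4S^*.
\end{gathered}
\end{equation}
A tilde marks the objects obtained for $Z=U_x$ and $\tau=0$.

After eliminating $Y$ and $E^i$, \eqref{dec} is a linear system of heat equations for the $M^i$ with bounded lower order terms. It has a unique solution, which lies in $C^1([0,T];W^{k,1})$ for every $k$. Put $m=2-\tau$ and
\[
\cN=\sup_t\|Y\|_{X^m}+\int_0^T\Big(\|Y\|_{X^m}+\sum_i\|E^i\|_{W^{5,1}}\Big)dt+\sum_i\cK(M^i).
\]
This quantity is finite, and
\begin{equation}\label{MN}
\|\cT M^i\|_1+\|E^i\|_1\le C\cN.
\end{equation}

\begin{proposition}\label{close}
We have $\cN\le C\big(\|Z(0)\|_{X^m}+\tau\tilde\cN+\sum_i\cI(M^i)\big)$.
\end{proposition}

\begin{proof}
Put $\mathcal B=\varrho\cN+\tau\tilde\cN+\sum_i\cI(M^i)$. We drop the index $i$, and write $\|\cdot\|$ for the norm of $L^1(0,T;W^{4,1})$.

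\emph{Step 1: the profile errors.} Apply Lemma \ref{errors}, where $R=\cT M-\Lambda E+\tau\Lambda\tM$. By \eqref{Ktriv} and \eqref{MN}, $\cK(M)\le C\mathcal B$.

Differentiate $\dot rM$ up to four times, substituting $M_x=\kappa M+E-\tau\tM$ and $\tM_x=\kappa\tM+\tilde E$ each time. The result is a combination, with bounded operator coefficients, of
\[
(\partial^l\dot r)M,\qquad(\partial^l\dot r)\partial^jE,\qquad\tau(\partial^l\dot r)\tM,\qquad\tau(\partial^l\dot r)\partial^j\tilde E\qquad(j,l\le4).
\]
The same holds for $g$. By Lemma \ref{errors} and \eqref{rb},
\[
\|\dot rM\|+\|gM\|\le C\mathcal B.
\]

\emph{Step 2: damping of $E$.} We have $\cT DM=D\cT M-\beta\dot r_iM$. By \eqref{dec} and \eqref{J},
\[
\cT E=D\Theta E+F,\qquad F=-(\kappa-\kappa_*)JY-\beta\dot r_iM+\tau\cT\tM.
\]
Here $\|F\|\le C\mathcal B$ and $E(0)=0$. Expand $D\Theta$ with \eqref{kflat} and $SS^*=I$. The terms $\delta SE_x$ on the two sides cancel, and we find
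\[
E_t+\lambda E_x-dE_{xx}+\frac{\delta^2}{4d}E=\Phi:=-\frac\delta4S^*E_x-\kappa^\flat\Theta E+F.
\]
The derivative of the heat kernel has $L^1$ norm $(\pi dt)^{-1/2}$. Duhamel's formula therefore gives
\[
\|E\|\le4d\delta^{-2}\|\Phi\|,\qquad\|E_x\|\le2\delta^{-1}\|\Phi\|.
\]
Hence $\|\Phi\|\le(\frac12+O(\delta))\|\Phi\|+\|F\|$, and so $\|E\|+\|E_x\|\le C\mathcal B$.

\emph{Step 3: damping of $Y$.} By \eqref{id2}, \eqref{J} and $\sum_i\pi r^i\tM^i=U_x-\tilde Y$,
\[
\cL Y+\Pi Y=\tau(B\tilde Y)_x-\sum_i\pi\Big[\dot rM+r\Theta E+(r-r_*)JY+(gM-BrE)_x\Big].
\]
Since $W^{3,1}\subset X^2$, the right side has norm at most $C\mathcal B$ in $L^1(0,T;X^m)$. Lemma \ref{damped} and Steps 1 and 2 give $\cN\le C\|Z(0)\|_{X^m}+C\mathcal B$. For small $\varrho$, the term $C\varrho\cN$ is absorbed.
\end{proof}

\subsection{Global-in-time estimates}
By \eqref{id1} and $\Sigma U_x=-U_t$,
\begin{equation}\label{rep}
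U_x=\sum_j\pi r^j\tM^j+\tilde Y,\qquad-U_t=\sum_j\pi r^j\Lambda^j\tM^j+\tilde Y',
\end{equation}
where $\tilde Y'=\Sigma\tilde Y+\sum_j\pi(g^j\tM^j-Br^j\tilde E^j)$. By Lemma \ref{errors}, $\|\tilde Y\|_1+\|\tilde Y'\|_1\le C\tilde\cN$. Inserting \eqref{rep} in $W_M$, we obtain
\begin{equation}\label{Ibound}
\cI(M)\le C\sum_j\int e^{-\alpha|x-y|}|(\Lambda_1-\Lambda_2)(M\otimes\tM^j)|+C\tilde\cN\sup_t\|M(t)\|_{L^1}.
\end{equation}

Let $\tau=0$. Then $\br{M^i}\le C\cN$ by \eqref{MN}. Lemma \ref{length} and Propositions \ref{inter} and \ref{close} give
\begin{equation}\label{final}
\cN\le C\|Z(0)\|_{X^2}+C\tilde\cN\cN,\qquad\sup_t\|Z(t)\|_{L^1}\le C\cN.
\end{equation}
For $Z=U_x$ this reads $\tilde\cN\le C\eps+C\tilde\cN^2$. All our constructions solve Cauchy problems forward in time. So $\tilde\cN$ is a continuous function of $T$, and it is at most $C\eps$ at $T=0$. For small $\eps$ we conclude that
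\begin{equation}\label{Nt}
\tilde\cN+\sum_j\big(\br{\tM^j}+\cI(\tM^j)\big)+\sup_t\|U_x(t)\|_{L^1}\le C\eps.
\end{equation}

Now integrate Lemma \ref{energy}(a) in $x$, with $m=10$ and $Z=U_x$:
\[
\|U_x(t)\|_{W^{10,1}}\le C\|U_x(0)\|_{W^{11,1}}+C\sup_{s\le t}\|U_x(s)\|_{L^1}\le C\eps.
\]
Thus $\|U(t)\|_{W^{10,\infty}}\le C\eps\le\varrho/2$. This improves \eqref{boot}. Hence the solution is global and the estimates hold for every $T$. The bound on a general $Z$ follows from \eqref{final} and \eqref{Nt}. \qed

\section{Dependence on the viscosity}\label{s:rate}

This section proves Proposition \ref{dnu}. We use \eqref{dec} with $\tau=1$. Put
\[
h=(1+T)^{1/3},\qquad\cN^*=\cN+\eps h^2.
\]
Fix $i$, and write $M=M^i$, $\tM=\tM^i$. Now $DM=E-\tM$, and $\|\tM\|_1$ may be of order $\eps T$. The square root in \eqref{defect} is designed to handle this term.

\emph{Step 1: different families.} For the pair $\mathbf M=(M,h\tM)$ we have $|\tM|\le(h^{-1}|\tM|\,|\mathbf M|)^{1/2}$. By \eqref{MN} and \eqref{Nt},
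\[
\dd(\mathbf M)\le C(\cN+\eps h+\eps T/h)\le C\cN^*.
\]
Lemmas \ref{length} and \ref{trans}, with \eqref{prod}, give
\begin{equation}\label{r1}
\sup_t\|M(t)\|_{L^1}\le C\cN^*,\qquad\int e^{-\alpha|x-y|}|M\otimes\tM^j|\le C\eps\cN^*\quad(j\ne i).
\end{equation}

\emph{Step 2: the same family.} Let $N^0=\tM\otimes\tM$, and let $\psi=\psi(x-y)$ be as in Lemma \ref{long}. Define $N=(N^1,N^2,N^3)$ by
\[
N^1=M\wedge\tM+\psi N^0,\qquad N^2=(S\tM)\wedge M-\psi S_1N^0,\qquad N^3=h^{-1}\psi^2N^0.
\]
Then $N_{00}$ vanishes on the diagonal. By \eqref{wedge}, $S_1N^1+N^2=Q(M\otimes\tM)$.

In $\cT N$ and $D_aN$, the terms containing $\cT M$, $\cT\tM$, $E$ or $\tilde E$ have $L^1$ norm at most $C\eps\cN^*$, by \eqref{r1}. Up to these terms,
\begin{align*}
\cT N&=\delta\psi'\big(QN^0,\ -S_1QN^0,\ 2h^{-1}\psi QN^0\big),\\
D_1N&=\big((\psi'-1)N^0,\ (1-\psi')S_2N^0-\psi'QN^0,\ 2h^{-1}\psi\psi'N^0\big),\\
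D_2N&=\big((1-\psi')N^0,\ (\psi'-1)S_1N^0,\ -2h^{-1}\psi\psi'N^0\big).
\end{align*}
Lemma \ref{long} with $\theta=1/h$ gives $\|\psi'QN^0\|_1\le C\eps^2h^2$. Since $1-\psi'\le|\psi|/h$, each remaining term is bounded by
\[
2h^{-1}|\psi||N^0|\le2\big(h^{-1}|N^0|\,|N|\big)^{1/2},
\]
and $h^{-1}\|N^0\|_1\le C\eps^2h^2$. Therefore $\dd(N)\le C\eps\cN^*$. By Lemma \ref{area},
\[
\int e^{-\alpha|x-y|}|Q(M\otimes\tM)|\le C\eps\cN^*.
\]

\emph{Step 3: conclusion.} Steps 1 and 2 and \eqref{Ibound} give $\cI(M^i)\le C\eps\cN^*$. Proposition \ref{close} yields $\cN\le C\eps+C\eps\cN^*$, so $\cN^*\le C\eps h^2$. By \eqref{r1}, $\|Z(T)\|_{L^1}\le C\eps h^2$. \qed

\section{Admissibility of the limit}\label{s:liu}

This section proves Proposition \ref{liu}. The link between viscous profiles and the Liu condition is classical; see Majda and Pego \cite{MP}. Here the interaction estimates replace the analysis of the profile equation.

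Let $(U_-,U_+,\sigma)$ be an approximate jump of the limit. For some $i$ we have $\sigma=\lambda_i+O(\varrho)$, and $U_+-U_-$ is parallel to $e_i+O(\varrho)$. Changing the sign of $e_i$ if necessary, assume $(U_+-U_-)_i>0$. Put
\[
F(V)=f(V)-f(U_-)-\sigma(V-U_-).
\]

\emph{Step 1: choice of good times.} Let $0<\theta<1$. Zoom in at the jump, approximate, and rescale to $\nu=1$. We obtain a solution $U$ as in Theorem \ref{main}, a time interval $I$ with $|I|\ge\theta^{-2}$, and a line $x=\gamma(t)$ such that
\[
\int_I\int_{|x-\gamma(t)|<\theta|I|}|U-U_\pm|\,dx\,dt\le\theta^2|I|^2.
\]
Here $\pm$ is the sign of $x-\gamma(t)$. Put $\Xi=U_t(x)\otimes U_x(y)-U_x(x)\otimes U_t(y)$. Insert \eqref{rep} in both factors. Lemma \ref{trans}, and Lemma \ref{long} with parameter $\sqrt\theta$, give
\[
\int_I\iint_{|x-y|<2\theta|I|}|\Xi|\le C\sqrt\theta\,|I|.
\]
Average these bounds and \eqref{Nt} over $I$, and let $\theta\to0$. We find a sequence of solutions, times and intervals $[a,b]$ along which
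\begin{gather*}
U(a)\to U_-,\qquad U(b)\to U_+,\qquad U_x(a)\to0,\qquad U_x(b)\to0,\\
\iint_{[a,b]^2}|\Xi|+\int|\tilde Y|+\sum_j\iint e^{-\alpha|x-y|}|W_{\tM^j}|\to0.
\end{gather*}
By the Rankine--Hugoniot relation, $\int_a^bU_t\to-\sigma(U_+-U_-)$. Integrating $\Xi$ in $y$ therefore gives
\begin{equation}\label{tw}
\int_a^b|U_t+\sigma U_x|\,dx\to0,\qquad\text{hence}\qquad\sup_{[a,b]}|BU_x-F(U)|\to0.
\end{equation}

\emph{Step 2: the direction of the gradient.} Let $\hat U$ lie strictly between $U_-$ and $U_+$ on the Hugoniot curve, with speed $\hat\sigma$. Let $x_0$ be the first point of $[a,b]$ where $U_i=\hat U_i$. Along a subsequence, $U(x_0)\to\bar U$ and $U_x(x_0)\to\xi$. Then
\[
\bar U_i=\hat U_i,\qquad\xi_i\ge0,\qquad B(\bar U)\xi=F(\bar U).
\]
We claim that $|\xi-\xi_ie_i|\le C_*\delta|\xi|$. We may assume $\xi\ne0$. As $U_{xx}$ is bounded, $|U_x|\ge|\xi|/2$ on an interval of fixed length around $x_0$. This interval eventually lies in $[a,b]$. We have
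\[
U_x(y)\otimes(\Lambda^j-\sigma)\tM^j(x)=W_{\tM^j}-(U_t+\sigma U_x)(y)\otimes\tM^j(x).
\]
By Step 1, $(\Lambda^j-\sigma)\tM^j\to0$ in $L^1$ of that interval.

For $j\ne i$ this means that $\tM^j\to0$. For $j=i$ it gives $(r^i(\Lambda^i)-r^i(\sigma))\tM^i\to0$. By \eqref{rep}, $U_x-r^i(\sigma)\pi\tM^i\to0$ in $L^1$ of the interval. Since $r^i(\sigma)=e_i+O(\delta)$ and the functions $U_x$ are equicontinuous, the claim follows.

\emph{Step 3: conclusion.} Write $F(\bar U)-F(\hat U)=(\bar A-\sigma)(\bar U-\hat U)$, where $\bar A=A_*+O(\varrho)$. There is a vector $l=e_i+O(\varrho)$ orthogonal to $(\bar A-\sigma)e_i^\perp$. Since $\bar U-\hat U\in e_i^\perp$,
\[
(\hat\sigma-\sigma)\,l\cdot(\hat U-U_-)=l\cdot F(\hat U)=l\cdot B(\bar U)\xi=(d_i+O(\delta))\xi_i\ge0.
\]
As $l\cdot(\hat U-U_-)>0$, we conclude that $\hat\sigma\ge\sigma$. \qed

\appendix
\section{Optimality of the rate}

We prove Theorem \ref{th3}. With $U=(a,w,z,v)$ and $g=z(w-z)$, take
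\[
f(U)=(a,\ 2w,\ ag,\ g-v),\qquad B=I.
\]
The speeds at $U_*=0$ are $1,2,0,-1$. In this example, small oscillations of $a$ modulate the width of a shock in $z$, and the modulation radiates a wave in $v$.

Fix a small $\eps$, then a large $K\ge1/\eps$, and let $\ell\to\infty$. Put $T=\ell^3$ and $k=1/(K\ell^2)$. Let $0\le\vartheta\le1$ be a cutoff equal to $1$ on $[-1,1]$. Take
\[
a_0=\frac{2+\vartheta(x/T)\cos kx}\ell,\qquad w_0=\eps,\qquad z_0=\frac\eps{1+e^{-\eps x/\ell}},\qquad v_0=0.
\]
Then $|U_0|_1\le C\eps$ for large $\ell$. For every viscosity $\nu\le1$ we have $w=\eps$, and the maximum principle gives $1\le\ell a\le3$ and $0\le z\le\eps$.

The primitive $Z=\int_{-\infty}^xz$ solves $Z_t+aZ_x(\eps-Z_x)=\nu Z_{xx}$. Since $z_0'=z_0(\eps-z_0)/\ell$, its initial value is a supersolution. So $Z(t)\le Z(0)$. Also $\int(z-\eps\mathbf 1_{x>0})\,dx=0$ for all time. Therefore
\[
V(t):=\int(Z-\eps x^+)\,dx=\int|x|\,|z-\eps\mathbf 1_{x>0}|\,dx
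\]
satisfies
\begin{equation}\label{V}
0\le V\le V(0)\le\frac{2\ell^2}\eps,\qquad V'=\nu\eps-\int ag\,dx,\qquad\int|x|g\,dx\le\eps V.
\end{equation}

Test the equation for $v$ with $\phi=e^{\nu k^2(t-T)}\sin k(x+t)$:
\[
I_\nu:=\int v(T,x)\sin k(x+T)\,dx=\int_0^T\!\!\int g\phi_x\,dx\,dt.
\]
By \eqref{V}, $|I_\nu|\le k\ell(V(0)+\nu\eps T)$. Thus the inviscid limit has $I_0=o(k\ell T)$.

Now let $\nu=1$. We have $|a(t,x)-a_0(x-t)|\le T\|a_0''\|_{L^\infty}\le C\ell^{-2}$. Hence, with $b(s)=\cos s/(2+\cos s)$,
\[
\phi_x/a=k\ell\big(b(kt)+O(\ell^{-1}+k|x|)\big).
\]
The mean of $b$ is $1-2/\sqrt3$. Using \eqref{V} and integrating by parts in time,
\[
\frac{I_1}{k\ell T}=\frac1T\int_0^T(\eps-V')\,b(kt)\,dt+o(1)=\Big(1-\frac2{\sqrt3}\Big)\eps+O\Big(\frac1{K\eps}\Big)+o(1).
\]
Choose $K$ to be a large multiple of $\eps^{-2}$. For large $\ell$,
\[
\|U^1(T)-U(T)\|_{L^1}\ge|I_1-I_0|\ge\frac{\eps k\ell T}{10}=\frac\eps{10K}\,T^{2/3}.
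\]
Rescaling $(t,x)$ by $T$ gives the viscosity $\nu=1/T$, and an error of at least $c\nu^{1/3}$ at time $1$. Replacing $\eps$ by $\eps/C$ completes the proof. \qed

\end{document}
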